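\documentclass[3p,10pt,nopreprintline]{elsarticle}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\biboptions{sort&compress}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\ddt}{\frac{\dd}{\dd t}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bt}{\bar\theta}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\begin{frontmatter}

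\title{Global strong solutions to the 1D full compressible Navier--Stokes
equations with temperature-dependent coefficients: hard spheres, arbitrary
data, and vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a one-dimensional ideal gas with viscosity $\mu\theta^\alpha$ and
heat conductivity $\kappa\theta^\beta$ between two walls held at temperature
$\bt$. For $0<\alpha=\beta\le\frac12$, a range that contains the hard-sphere
gas, we prove that all $H^2$ data with positive density and temperature
generate a unique global strong solution. There is no restriction on the size
of the data, the wall temperature, the adiabatic exponent or the Prandtl
number. If $0<\alpha=\beta\le\min\{\frac14,\kappa^2/(\kappa+\mu)^2\}$, the
same holds for compatible data containing vacuum. For large $\bt$ we also
extend the vacuum theorem of Li, Lu and Shang from $\alpha>2$,
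$\beta>2\alpha+4$ to $\alpha>\frac12$, $\beta>|\alpha-1|$, and we prove
uniqueness. The main tools are a two-point interaction functional, which
bounds the temperature from below before any density bound is known, and a
multiscale estimate of the stress along a single particle path, which replaces
the Kazhikhov representation formula.
\end{abstract}

\end{frontmatter}

\section{Introduction}\label{sec:intro}

A viscous, heat-conducting ideal gas in the interval $(0,1)$ has density
$\rho$, velocity $u$ and temperature $\theta$ governed by
\begin{equation}\label{eq:NSF}
\left\{
\begin{aligned}
 &\rho_t+(\rho u)_x=0,\\
 &\rho\dot u+(R\rho\theta)_x=(\mu\theta^\alpha u_x)_x,\\
 &\rho\dot\theta+R\rho\theta u_x
   =\mu\theta^\alpha u_x^2+(\kappa\theta^\beta\theta_x)_x .
\end{aligned}\right.
\end{equation}
Here $\dot f=f_t+uf_x$, the constants $R,\mu,\kappa$ are positive, and the
specific heat equals one. The boundary and initial conditions are
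\begin{equation}\label{eq:data}
 (u,\theta)|_{x=0,1}=(0,\bt),\qquad
 (\rho,u,\theta)|_{t=0}=(\rho_0,u_0,\theta_0).
\end{equation}
Kinetic theory gives $\alpha=\beta$, with the value $\frac12$ for hard spheres
and values above $\frac12$ for inverse-power potentials \cite{CC}. We ask
whether large data give global strong solutions.

For constant viscosity the answer is yes. This is due to Kazhikhov and
Shelukhin \cite{KS} for constant conductivity, and to Pan and Zhang \cite{PZ}
for $\beta>0$. Wen and Zhu \cite{WZ} and Li \cite{Li} allowed vacuum. The
density bounds in this theory come from integrating the momentum equation
along particle paths, which is no longer possible in closed form when the
viscosity depends on $\theta$. Jenssen and Karper \cite{JK} pointed out this
obstruction.

For $\alpha>0$, the large-data theorems known to us all contain a small
parameter that is chosen after the size of the data. Liu, Yang, Zhao and Zou
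\cite{LYZZ} take the adiabatic exponent close to one. Wang and Zhao
\cite{WaZh}, Sun, Zhang and Zhao \cite{SZZ}, and recently Wang and Zhang
\cite{WangZhang} take $\alpha$ small. Li, Lu and Shang \cite{LLS} introduced a
third regime. They solve \eqref{eq:NSF}--\eqref{eq:data} with vacuum when
$\alpha>2$, $\beta>2\alpha+4$ and $\bt$ is large, leaving uniqueness open. Chen
\cite{Chen} then treated the Cauchy problem without vacuum at high far-field
temperature, for $\alpha\ge\frac12$, $\beta\ge0$ and $\alpha+\beta>1$.

Hard spheres lie outside all of these results. When $\alpha=\beta=\frac12$, the
system is invariant under
$(\rho,u,\theta)(x,t)\mapsto(\rho,Lu,L^2\theta)(x,Lt)$, so raising the
temperature does not strengthen the dissipation. We solve this case, and the
whole range $0<\alpha=\beta\le\frac12$, with no small parameter. In an explicit
part of the range we allow vacuum as well. We also enlarge the exponent range
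of \cite{LLS} so that it contains every $\alpha=\beta>\frac12$.

The difficulty is that the lower bound for the temperature, the upper bound for
the density and the upper bound for the temperature each seem to require the
others. We obtain them in this order.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item The pressure work is, up to controlled errors, the time derivative of a
two-point functional localized in the $(u,\theta)$ half-plane. The errors carry
the mass of the gas that is in a similar state. This gain makes a De Giorgi
iteration for $\log(1/\theta)$ superlinear. The functional is modelled on those
of Glimm \cite{Glimm} and Bony \cite{Bony}. De Giorgi's method was applied to
temperature lower bounds, in a different setting, by Mellet and Vasseur
\cite{MV}.
\item The ratio of stress to viscosity at one particle is written as a sum over
dyadic scales. With suitable averages, each term is a time derivative plus a
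quantity that Hardy's inequality bounds by the dissipation. This controls the
density.
\item For positive density, a three-point maximum principle in the spirit of
Kruzhkov \cite{Kr} gives a H\"older estimate for $u$ with an explicit exponent.
Together with exponential integrability of $\theta$, it bounds the temperature
from above.
\item With vacuum we estimate material derivatives, as in Hoff \cite{Hoff} and
\cite{LLS}. At arbitrary temperature, the weight $\theta^{\alpha^2}$ turns the
dangerous cubic terms into part of a positive quadratic form. At high
temperature, we estimate the logarithm of the material energy, and no time
weight is needed.
\end{enumerate}

Section~\ref{sec:main} states the results and Section~\ref{sec:basic} collects
the basic identities. Sections~\ref{sec:interaction} and \ref{sec:density}
prove the pointwise bounds in (i) and (ii). Derivatives are estimated in
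Section~\ref{sec:derivative} at arbitrary temperature and in
Section~\ref{sec:high} at high temperature. Section~\ref{sec:construction}
constructs the solutions and proves uniqueness.

\section{Main theorems}\label{sec:main}

We write $\norm\cdot$ and $\norm\cdot_\infty$ for the norms of $L^2(0,1)$ and
$L^\infty(0,1)$. Unless a domain is shown, $\int$ is taken over $(0,1)$ and
$\iint$ over $(0,1)\times(0,T)$. The solution class is that of \cite{LLS}.

\begin{definition}\label{def:strong}
A strong solution on $[0,T]$ is a triple with $\rho\ge0$ and $\theta>0$ that
satisfies \eqref{eq:NSF} almost everywhere, attains \eqref{eq:data}, and has
the regularity
\begin{gather*}
 \rho\in C([0,T];H^2),\quad \rho_t\in C([0,T];H^1),\quad
 u,\theta-\bt\in C([0,T];H^2\cap H^1_0)\cap L^2(0,T;H^3),\\
 \sqrt\rho\,\dot u,\sqrt\rho\,\dot\theta\in L^\infty(0,T;L^2),\qquad
 \dot u,\dot\theta\in L^2(0,T;H^1_0).
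\end{gather*}
It is global if this holds for every $T<\infty$.
\end{definition}

We make the following assumptions on the data.
\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=3.2em]
\item $\rho_0\in H^2$, $\rho_0\ge0$, and $m:=\int\rho_0>0$.
\item $u_0,\theta_0-\bt\in H^2\cap H^1_0$, and $\theta_0>0$ on $[0,1]$.
\item There are $g_1,g_2\in L^2$ such that
\[
 (\mu\theta_0^\alpha u_{0x}-R\rho_0\theta_0)_x=\sqrt{\rho_0}\,g_1,\qquad
 (\kappa\theta_0^\beta\theta_{0x})_x+\mu\theta_0^\alpha u_{0x}^2
 -R\rho_0\theta_0u_{0x}=\sqrt{\rho_0}\,g_2 .
\]
\end{enumerate}
The compatibility condition (H3) holds automatically when $\min\rho_0>0$.

\begin{theorem}[Arbitrary data and arbitrary temperature]\label{thm:A}
Let $R,\mu,\kappa,\bt>0$ and $\alpha=\beta$, and let the data satisfy
\textup{(H1)--(H3)}. Assume that either
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item $0<\alpha\le\frac12$ and $\min\rho_0>0$, or
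\item $0<\alpha\le\min\bigl\{\frac14,\kappa^2/(\kappa+\mu)^2\bigr\}$.
\end{enumerate}
Then \eqref{eq:NSF}--\eqref{eq:data} has a unique global strong solution. In
case \textup{(a)} the density remains positive.
\end{theorem}

\begin{theorem}[Vacuum at high temperature]\label{thm:B}
Let $R,\mu,\kappa>0$, $K_0\ge1$, and
\begin{equation}\label{eq:range}
 \alpha>\tfrac12,\qquad \beta>|\alpha-1| .
\end{equation}
There are $\Theta_0$ and $M$, depending only on $R,\mu,\kappa,\alpha,\beta$ and
$K_0$, with the following property. If $\bt\ge\Theta_0$ and the data satisfy
\textup{(H1)--(H3)} and
\begin{equation}\label{eq:size}
 \norm{\rho_0}_\infty+\norm{u_{0x}}+\norm{\theta_{0x}}\le K_0,\qquad
 \norm{g_1}+\norm{g_2}\le\bt^{K_0},
\end{equation}
then \eqref{eq:NSF}--\eqref{eq:data} has a unique global strong solution, and
\[
 0\le\rho\le M,\qquad \tfrac12\bt\le\theta\le\tfrac32\bt
 \qquad\text{on }[0,1]\times[0,\infty).
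\]
\end{theorem}

The hypotheses of \cite[Theorem~2.2]{LLS} imply those of Theorem~\ref{thm:B}
with a larger $K_0$. Table~\ref{tab} compares the results. For hard potentials
at arbitrary temperature, our proof leaves only one way for a solution to break
down.

\begin{proposition}[Continuation criterion]\label{prop:criterion}
Let $\frac12<\alpha=\beta<1$, and assume \textup{(H1)}, \textup{(H2)} and
$\min\rho_0>0$. If the maximal existence time $T^*$ of the strong solution is
finite, then $\inf_{[0,1]\times[0,T^*)}\theta=0$.
\end{proposition}

\begin{table}[ht]
\centering\small
\caption{Large-data results with temperature-dependent viscosity.}\label{tab}
\begin{tabular}{@{}llll@{}}
\toprule
Result & Exponents & Condition depending on the data & Vacuum\\
\midrule
\cite{LYZZ} & general laws & adiabatic exponent near $1$ & no\\
\cite{SZZ,WangZhang} & $\beta\ge0$ & $\alpha$ small & no\\
\cite{LLS} & $\alpha>2$, $\beta>2\alpha+4$ & high temperature & yes\\
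\cite{Chen} & $\alpha\ge\frac12$, $\beta\ge0$, $\alpha+\beta>1$
 & high temperature & no\\
\midrule
Theorem~\ref{thm:A}(a) & $0<\alpha=\beta\le\frac12$ & none & no\\
Theorem~\ref{thm:A}(b)
 & $0<\alpha=\beta\le\min\{\frac14,\kappa^2/(\kappa+\mu)^2\}$ & none & yes\\
Theorem~\ref{thm:B} & $\alpha>\frac12$, $\beta>|\alpha-1|$
 & high temperature & yes\\
\bottomrule
\end{tabular}
\end{table}

\begin{remark}[The condition $\beta>\alpha-1$]
This condition does not appear in \cite{Chen}, and it is tied to vacuum.
Suppose that $\beta<\alpha-1$, that $\rho_0=0$ on $[x_1,x_2]$, and that
$u_0(x_1)\ne u_0(x_2)$. Put
$N(\theta)=\kappa\theta^{\beta-\alpha+1}/(\mu(\beta-\alpha+1))<0$. By (H3), the
stress and the total energy flux are constant on $[x_1,x_2]$, so
$N(\theta_0)+u_0^2/2$ is an affine function of $u_0$ there. Evaluating it at
the midpoint of the range of $u_0$ gives
$\frac18|u_0(x_2)-u_0(x_1)|^2\le\max|N(\theta_0)|$. Under \eqref{eq:size} the
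right side tends to zero as $\bt\to\infty$. Such a velocity is therefore
incompatible with high temperature.
\end{remark}

\begin{remark}[What is not proved]
We do not remove the temperature threshold for $\alpha>\frac12$, and
Theorem~\ref{thm:A} requires $\alpha=\beta$. For hard spheres, the estimates of
Sections~\ref{sec:interaction} and \ref{sec:density} are uniform near vacuum,
but we do not obtain strong solutions with vacuum. The bounds behind
Theorem~\ref{thm:A} depend on the time interval, and we make no claim there
about large-time behavior.
\end{remark}

\section{Relative entropy and material identities}\label{sec:basic}

Set $\nu=\mu\theta^\alpha$, $\varkappa=\kappa\theta^\beta$ and
$p=R\rho\theta$. With the stress $F=\nu u_x-p$ and the heat flux
$G=\varkappa\theta_x$, the last two equations of \eqref{eq:NSF} become
\begin{equation}\label{eq:FG}
 \rho\dot u=F_x,\qquad \rho\dot\theta=G_x+Fu_x .
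\end{equation}
In Sections~\ref{sec:basic}--\ref{sec:high}, unless stated otherwise,
$(\rho,u,\theta)$ is a strong solution on $[0,T]$ with positive density. Our
goal is the estimate
\begin{equation}\label{eq:goal}
 \sup_{[0,T]}\Bigl(\norm{(\rho,\theta,\theta^{-1})}_\infty
 +\norm{(u_x,\theta_x,\sqrt\rho\,\dot u,\sqrt\rho\,\dot\theta)}\Bigr)
 +\int_0^T\norm{(\dot u_x,\dot\theta_x)}^2\dd t\le C .
\end{equation}
The identities in this section are standard; compare
\cite[Sections~3 and 4.1]{LLS}.

Multiply the equations in \eqref{eq:FG} by $u$ and $1-\bt/\theta$, and use
$\ddt\int\rho\log\rho=-\int\rho u_x$. This gives the relative entropy identity
\begin{equation}\label{eq:entropy}
 \ddt\int\rho\Bigl(\frac{u^2}2+R\bt\log\frac\rho m
 +\theta-\bt-\bt\log\frac\theta\bt\Bigr)+\bt\int D=0,
 \qquad D:=\frac{\nu u_x^2}\theta+\frac{G\theta_x}{\theta^2},
\end{equation}
and the differentiated integral is nonnegative. By the boundary conditions,
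$u_x$ and $G$ each vanish somewhere. Hence
\begin{equation}\label{eq:anchor}
 \norm F_\infty\le\norm p_\infty+m^{1/2}\norm{\sqrt\rho\,\dot u},\qquad
 \norm G_\infty\le\int\rho|\dot\theta|+\int|Fu_x| .
\end{equation}

For $a,b\in H^1_0$, the linearizations of $F$ and $G$ in the direction $(a,b)$
are
\[
 F^\sharp=\nu a_x+(\alpha\nu u_x-p)\frac b\theta,\qquad
 G^\sharp=(\varkappa b)_x .
\]
Given smooth positive weights $w_1(\theta)$ and $w_2(\theta)$, define
\begin{equation}\label{eq:form}
 \fa(a,b)=\int\Bigl[F^\sharp(w_1a)_x+G^\sharp(w_2b)_x
 -(u_xF^\sharp+Fa_x)w_2b\Bigr].
\end{equation}

\begin{lemma}[Material identities]\label{lem:material}
We have
\begin{align}
 \ddt\int\Bigl(\frac\nu2u_x^2-pu_x\Bigr)+\int\rho\dot u^2
 &=\int\Bigl(\frac\alpha2\nu u_x^2-pu_x\Bigr)\frac{\dot\theta}\theta
 +\int pu_x^2-\frac12\int\nu u_x^3,\label{eq:first-u}\\
 \frac12\ddt\int G^2+\int\rho\varkappa\dot\theta^2
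 &=\int\varkappa\dot\theta Fu_x-\frac12\int u_xG^2 .\label{eq:first-theta}
\end{align}
Moreover, with $(a,b)=(\dot u,\dot\theta)$ and
$\Bcal=\int\rho(w_1a^2+w_2b^2)$,
\begin{equation}\label{eq:second}
 \frac12\Bcal'+\fa(a,b)=\frac12\int\rho(\dot w_1a^2+\dot w_2b^2)
 +\int u_x\bigl[F(w_1a)_x+G(w_2b)_x-Fu_xw_2b\bigr].
\end{equation}
\end{lemma}

\begin{proof}
Take $(a,b)=(\dot u,\dot\theta)$. The material derivative of $u_x$ is
$a_x-u_x^2$, and $\dot\rho=-\rho u_x$. Hence $\dot F=F^\sharp-Fu_x$ and
$\dot G=G^\sharp-Gu_x$. Testing \eqref{eq:FG} with $a$ and $\varkappa b$, and
using $\ddt\int f=\int(\dot f+u_xf)$, gives \eqref{eq:first-u} and
\eqref{eq:first-theta}. Applying $f\mapsto f_t+(uf)_x$ to \eqref{eq:FG} gives
\[
 \rho\dot a=(F^\sharp-Fu_x)_x,\qquad
 \rho\dot b=(G^\sharp-Gu_x)_x+u_xF^\sharp+Fa_x-Fu_x^2 .
\]
Test these with $w_1a$ and $w_2b$. This is legitimate, because in the mass
coordinate $a$ and $b$ lie in $L^2H^1_0$ and their time derivatives lie in
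$L^2H^{-1}$.
\end{proof}

\section{The interaction functional and the lower bound for the temperature}
\label{sec:interaction}

In Sections~\ref{sec:interaction}--\ref{sec:derivative} we take
$\alpha=\beta$, put $\lambda=\kappa/\mu$, and assume that
\begin{equation}\label{eq:standing}
 0<\alpha\le\tfrac12,\qquad\text{or}\qquad
 \tfrac12<\alpha<1\ \text{ and }\ \theta\ge c_*>0\ \text{ on }[0,1]\times[0,T].
\end{equation}
In Sections~\ref{sec:interaction} and \ref{sec:density}, the positive constants
$c,C$ depend only on $R,\mu,\kappa,\alpha,\bt,c_*$ and on upper bounds for $T$
and $\norm{(\rho_0,u_0,\theta_0,\theta_0^{-1})}_\infty$. They do not depend on
$\min\rho_0$. By \eqref{eq:entropy},
\begin{equation}\label{eq:basic}
 \sup_{[0,T]}\int\rho\bigl(u^2+\theta+|\log\theta|+\log(e+\rho)\bigr)
 +\iint D\le C .
\end{equation}
Define
\[
 S=\frac{F^2}{\nu\theta}+\frac{G\theta_x}{\theta^2},\qquad
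 P=\frac{p^2}{\nu\theta}.
\]
Then $S\le2D+2P$ and $R\rho|u_x|\le\sqrt{PD}$.

Write $z=(u,\theta)\in\mathbb H:=\mathbb R\times(0,\infty)$ and $z_b=(0,\bt)$.
For $\Phi\in C^2(\mathbb H)$, \eqref{eq:FG} gives
\begin{equation}\label{eq:Phi}
\begin{gathered}
 \rho\dot\Phi=(\Phi_uF+\Phi_\theta G)_x-\Rcal_\Phi,\\
 \Rcal_\Phi=(\Phi_{uu}-\Phi_\theta)Fu_x+\Phi_{u\theta}(F\theta_x+Gu_x)
 +\Phi_{\theta\theta}G\theta_x .
\end{gathered}
\end{equation}
Since $\varkappa=\lambda\nu$,
\begin{equation}\label{eq:R-bound}
 |\Rcal_\Phi|\le C[\Phi]\sqrt{SD},\qquad
 [\Phi]:=\theta|\Phi_\theta|+\theta|\Phi_{uu}|+\theta^{3/2}|\Phi_{u\theta}|
 +\theta^2|\Phi_{\theta\theta}| .
\end{equation}
Substituting $u_x=(F+p)/\nu$ and $\theta_x=G/(\lambda\nu)$, we also have
\begin{equation}\label{eq:R-split}
\begin{gathered}
 \Rcal_\Phi=\frac{\mathfrak q_\Phi}\nu
 +\frac p\nu\bigl((\Phi_{uu}-\Phi_\theta)F+\Phi_{u\theta}G\bigr),\\
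 \mathfrak q_\Phi=(\Phi_{uu}-\Phi_\theta)F^2+(1+\lambda^{-1})\Phi_{u\theta}FG
 +\lambda^{-1}\Phi_{\theta\theta}G^2 .
\end{gathered}
\end{equation}
The pressure term in \eqref{eq:R-split} has the form $\rho(A(z)F+B(z)G)$. The
next lemma estimates all such terms.

\subsection{The interaction estimate}

For $0<\eps\le1$, write $z\sim_\eps z'$ if $|\log(\theta/\theta')|\le\eps$ and
$|u-u'|\le\eps(\sqrt\theta+\sqrt{\theta'})$.

\begin{lemma}[Interaction estimate]\label{lem:interaction}
Let $A,B\in C^2(\mathbb H)$ vanish near the set $\{z:z\sim_\eps z_b\}$. Put
\begin{align*}
 W(z)&=\sum_{i+j\le2}\theta^{i/2+j}
 \bigl(\theta^{1/2}|\partial_u^i\partial_\theta^jA|
 +\theta|\partial_u^i\partial_\theta^jB|\bigr),\\
 K(x,t)&=\int_{\{x':\,z(x',t)\sim_\eps z(x,t)\}}\rho(x',t)
 \bigl[W(z(x,t))+W(z(x',t))\bigr]\dd x' .
\end{align*}
Then, with $C$ independent of $A$, $B$ and $\eps$,
\[
 \sup_{t\le T}\Bigl|\int_0^t\!\!\int\rho(AF+BG)\Bigr|
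 \le C\sup_{[0,T]}\int\rho K+\frac C\eps\iint K\sqrt{SD}.
\]
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(-1,1)$ equal to one near $0$, and define
\[
 \Gamma(z,z')=\chi\Bigl(\frac{u-u'}{\eps\sqrt\theta}\Bigr)
 \chi\Bigl(\frac{\log(\theta/\theta')}\eps\Bigr)
 \bigl[A(z)(u-u')+B(z)(\theta-\theta')\bigr].
\]
This function is supported where $z\sim_\eps z'$, and there the bracket is at
most $C\eps W(z)$. Each derivative $\sqrt\theta\,\partial_u$ or
$\theta\partial_\theta$, in either variable, costs at most a factor $C/\eps$.
Hence
\[
 |\Gamma|+\eps[\Gamma(\cdot,z')]+\eps[\Gamma(z,\cdot)]
 \le CW(z)\mathbf 1_{z\sim_\eps z'} .
\]
On the diagonal $z=z'$ we have $\nabla_z\Gamma=-\nabla_{z'}\Gamma=(A,B)$. Both
gradients vanish if $z=z_b$ or $z'=z_b$. Consider
\[
 \mathcal I(t)=\int_0^1\!\!\int_0^x\rho(x,t)\rho(x',t)
 \Gamma\bigl(z(x,t),z(x',t)\bigr)\dd x'\dd x .
\]
The flow preserves mass and the order of particles, so $\mathcal I'$ is obtained
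by taking material derivatives of $\Gamma$. Apply \eqref{eq:Phi} in
$x\in(x',1)$ for fixed $x'$, and in $x'\in(0,x)$ for fixed $x$. The fluxes
vanish at the walls, and each of the two diagonal terms equals
$-\int\rho(AF+BG)$. By \eqref{eq:R-bound},
\[
 \Bigl|\mathcal I'+2\int\rho(AF+BG)\Bigr|\le\frac C\eps\int K\sqrt{SD}.
\]
Since $|\mathcal I|\le C\int\rho K$, integration in time completes the proof.
\end{proof}

Fix $\zeta\in C_c^\infty(\mathbb H;[0,1])$ equal to one near
$\{z\sim_1z_b\}$.

\begin{lemma}[Pressure estimate]\label{lem:pressure}
We have $\iint(P+S)\le C$.
\end{lemma}

\begin{proof}
Let $A_0=\zeta+(1-\zeta)/\nu$, so that $c\le\nu A_0\le C$, and let
$\Phi=u\zeta$. Apply Lemma~\ref{lem:interaction} with $\eps=1$,
$A=A_0-\Phi_u$ and $B=-\Phi_\theta$. Then $W\le C\theta^{1/2-\alpha}$. By
\eqref{eq:basic}, Chebyshev's inequality and \eqref{eq:standing},
\[
 K\le C\theta^{1/2-\alpha}\min\{1,\theta^{-1}\}\le C .
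\]
Thus $|\iint\rho(AF+BG)|\le C+C\iint\sqrt{SD}$.

The function $\Psi=\int_0^x\rho-mx$ is bounded, vanishes at the walls, and
satisfies $\dot\Psi=-mu$. By \eqref{eq:Phi},
\[
 \ddt\int\rho\Phi\Psi=-\int(\rho-m)(\Phi_uF+\Phi_\theta G)
 -\int\Psi\Rcal_\Phi-m\int\rho u\Phi .
\]
As $\Phi$ has compact support, $|\Phi_uF+\Phi_\theta G|\le C\sqrt S$ and
$[\Phi]\le C$. Adding the two resulting estimates gives
\[
 \Bigl|\iint\rho A_0F\Bigr|\le C+C\iint\bigl(\sqrt S+\sqrt{SD}\bigr).
\]
Finally, $cP\le\rho A_0p=\rho A_0\nu u_x-\rho A_0F\le C\sqrt{PD}-\rho A_0F$.
The claim follows from $S\le2D+2P$, Young's inequality and \eqref{eq:basic}.
\end{proof}

\subsection{Lower bound and second moments}

\begin{proposition}[Lower bound for the temperature]\label{prop:lower}
We have $\theta\ge c$ on $[0,1]\times[0,T]$.
\end{proposition}

\begin{proof}
By \eqref{eq:standing} we may assume $\alpha\le\frac12$. Let
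$\ell=\log(\bt/\theta)$, and let $k\ge\max\{1,\max\ell(\cdot,0)\}$ be chosen
below. Put $k_n=k(2-2^{-n})$, $d_n=k_{n+1}-k_n=k2^{-n-1}$, and
\[
 Y_n=\sup_{[0,T]}\int\rho(\ell-k_n)_++\iint_{\{\ell>k_n\}}S .
\]
By \eqref{eq:basic} and Lemma~\ref{lem:pressure}, $Y_n\le C$ independently of
$n$ and $k$.

Take a smooth nondecreasing $\eta$ that equals $0$ below $k_n+d_n/2$ and $1$
above $k_{n+1}$, with $|\eta'|+|\eta''|\le C4^n$. For
$\Phi=\int_{-\infty}^\ell\eta$ we have $\Phi_\theta=-\eta/\theta$ and
$\Phi_{\theta\theta}\ge\eta/\theta^2$. Hence
$\Rcal_\Phi\ge\eta S+R\rho\eta F/\nu$. Since $\Phi$ vanishes initially and near
the walls, \eqref{eq:Phi} gives
\[
 Y_{n+1}\le2R\sup_{t\le T}\Bigl|\int_0^t\!\!\int\rho\frac{\eta(\ell)}\nu F\Bigr| .
\]
Apply Lemma~\ref{lem:interaction} with $A=\eta(\ell)/\nu$, $B=0$ and
$\eps=2^{-n-3}\le d_n/4$. On the support of $A$ we have
$\theta^{1/2-\alpha}\le\bt^{1/2-\alpha}$; this is where $\alpha\le\frac12$ is
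essential. Therefore $W\le C4^n\mathbf 1_{\ell\ge k_n+d_n/2}$ and
\[
 K\le C4^nm_n\mathbf 1_{\ell\ge k_n+d_n/4},\qquad
 m_n:=\sup_{[0,T]}\int_{\{\ell\ge k_n+d_n/4\}}\rho\le\frac{2^{n+3}}kY_n .
\]
Using $\iint D\le C$ and $Y_n\le C$, we obtain
\[
 Y_{n+1}\le C\bigl(4^nm_n^2+8^nm_nY_n^{1/2}\bigr)\le\frac Ck16^nY_n^{3/2},
\]
with $C$ independent of $k$. Fix $k$ so large that $Ck^{-1}Y_0^{1/2}\le16^{-2}$.
By induction $Y_n\le16^{-2n}Y_0\to0$. As $\rho>0$, this means $\ell\le2k$.
\end{proof}

\begin{lemma}[Second moments]\label{lem:moments}
Let $E=\theta+u^2/2$ and $H=(EF^2+G^2)/\nu$. Then
\begin{equation}\label{eq:moments}
 \sup_{[0,T]}\int\rho E^2+\iint H+\int_0^T\norm\theta_\infty^2\dd t\le C .
\end{equation}
\end{lemma}

\begin{proof}
Take $\Phi=(\theta-\bt)^2+2\theta u^2+Lu^4$. Then $\nabla\Phi(z_b)=0$ and
\[
 \Phi_{uu}-\Phi_\theta=2(\theta+\bt)+(12L-2)u^2,\qquad
 \Phi_{u\theta}=4u,\qquad\Phi_{\theta\theta}=2 .
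\]
Fix $L=L(\lambda)$ so large that $\mathfrak q_\Phi\ge c\nu H$. By
\eqref{eq:Phi} and \eqref{eq:R-split},
\[
 \ddt\int\rho\Phi+c\int H\le-\int\rho(A_1F+B_1G),\qquad
 (A_1,B_1)=\frac{R\theta}\nu(\Phi_{uu}-\Phi_\theta,\Phi_{u\theta}).
\]
The part $\zeta\rho(A_1F+B_1G)$ is bounded by $C\sqrt{PS}$, which is integrable.
For the rest, apply Lemma~\ref{lem:interaction} with $\eps=1$ and
$(A,B)=(1-\zeta)(A_1,B_1)$. As $\theta\ge c$, we have
$W\le C\theta^{3/2-\alpha}E$ along the solution.

Put $N=1+\sup_{[0,T]}\int\rho E^2$ and $s=(\frac12-\alpha)_+<\frac12$. By
H\"older's inequality and \eqref{eq:basic}, $\int\rho E^{1+s}\le CN^s$. If
$z\sim_1z'$, then $E$ and $E'$ are comparable. Chebyshev's inequality therefore
gives
\[
 K\le C\theta^{3/2-\alpha}E\cdot E^{-1-s}N^s\le CN^s\theta .
\]
Since $\theta^2S\le CH$ and $\Phi\ge cE^2-C$, we conclude that
\[
 N+\iint H\le C+CN^s\Bigl(1+\Bigl(\iint H\Bigr)^{1/2}\Bigr).
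\]
Because $2s<1$, this bounds $N$ and $\iint H$. The last term of
\eqref{eq:moments} is controlled through $|\theta_x|\le C\sqrt H$.
\end{proof}

\section{Pointwise bounds for the density}\label{sec:density}

Along a particle path $x_*(t)$ we have
\begin{equation}\label{eq:logrho}
 \ddt\log\rho=-\frac F\nu-\frac p\nu .
\end{equation}
For constant $\nu$, the time integral of $F/\nu$ is controlled through the
momentum, as in \cite{KS}. The next proposition is the substitute for variable
$\nu$.

\begin{proposition}[The stress along a particle path]\label{prop:trace}
Let $\rho^*=\sup_{[0,1]\times[0,T]}\rho$. For every particle path and every
$t\le T$,
\[
 \Bigl|\int_0^t\frac F\nu(x_*(s),s)\dd s\Bigr|\le C\sqrt{\log(e+\rho^*)} .
\]
\end{proposition}

\begin{proof}
Let $\Sigma=G+Fu$, so that $\rho\dot E=\Sigma_x$. Extend $\rho,F,\Sigma$ evenly
and $u,E-\bt$ oddly across both walls. The continuity equation,
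$\rho\dot u=F_x$ and $\rho\dot E=\Sigma_x$ then hold on $\mathbb R$.

For $j\ge1$, put $r=2^{-j}$ and $I=I_j=[x_*-r,x_*+r]\cap[0,1]$. We use the
following quantities, which depend on $j$ and $t$:
\[
 \vartheta=\min_I\theta,\qquad\omega=\osc_Iu,\qquad
 \delta=\osc_I\theta+\omega^2,\qquad m_I=\int_I\rho .
\]
The part of $[x_*-r,x_*+r]$ outside $[0,1]$ is the mirror image of a part of
$I$. Integrals of $\rho$, $|F|$ and $\rho|u|$ over the whole window, and
oscillations of the oddly extended functions, are thus at most twice those
over $I$.

\emph{Step 1: averages of the stress.} Let
\[
 \varphi^\pm=(r-|x-x_*|)_+\mathbf 1_{\pm(x-x_*)>0},\qquad
 \tau^\pm=\int_{\mathbb R}\rho\varphi^\pm,\qquad
 \varphi=\varphi^++\varphi^-,\qquad\tau=\tau^++\tau^- .
\]
Let $F^\pm$ be the mean of $F$ between $x_*$ and $x_*\pm r$, and define
\[
 F_j=\frac{\tau^-F^++\tau^+F^-}\tau,\qquad
 k_j=\frac{\tau^-\varphi^+-\tau^+\varphi^-}{r\tau},\qquad
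 Q_j=\int_{\mathbb R}\rho k_ju .
\]
The weights are chosen so that $\int_{\mathbb R}\rho k_j=0$ at all times. Since
$\int_{\mathbb R}\varphi^\pm F_x=\pm r(F^\pm-F(x_*))$, and the jump of $k_j$
moves with the flow,
\begin{equation}\label{eq:Qj}
 F_j-F(x_*)=Q_j'-e_j,\qquad
 e_j=\int_{\mathbb R}\rho\dot k_j\,\bigl(u-u(x_*)\bigr).
\end{equation}
Now $|k_j|\le\varphi/r\le1$, $|\dot\varphi^\pm|\le2\omega$, and
$|(\tau^+/\tau)'|\le Cm_I\omega/\tau$. It follows that
\begin{equation}\label{eq:Qbounds}
 |F_j|\le\frac Cr\int_I|F|,\qquad
 |Q_j|\le C\min\Bigl\{\frac{\tau\omega}r,\int_I\rho|u|\Bigr\},\qquad
 |e_j|\le\frac{Cm_I\omega^2}r .
\end{equation}
The same bounds hold for $F_{j+1},Q_{j+1},e_{j+1}$ with the right sides taken
at level $j$, because $\tau$, $\omega$ and $I$ decrease as $j$ increases.

\emph{Step 2: averages of the temperature.} Let $u_j$ and $E_j$ be the means of
$u$ and $E$ with respect to $\tau^{-1}\rho\varphi\dd x$. Set
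\[
 \theta_j=E_j-\tfrac12u_j^2,\qquad f_j=\frac1{\mu\theta_j^\alpha}.
\]
These means are averages over $I$ with respect to a single probability measure.
Indeed, suppose that the window contains the wall $0$; the other wall is
similar. Folding gives the density
$\tau^{-1}\rho(x)(\varphi(x)-\varphi(-x))\ge0$ on $I$, and the remaining weight
sits at the wall, where $(u,E)=(0,\bt)$. Thus $\theta_j$ is a mean of $\theta$
plus half a variance of $u$. Both $\theta_j$ and $\theta_{j+1}$ therefore lie in
$[\vartheta,\vartheta+\delta]$.

On $I$ we have $\Sigma-u_jF=G+F(u-u_j)$, and the function
$E-u_ju=\theta+\frac12(u-u_j)^2-\frac12u_j^2$ has oscillation at most $\delta$.
Differentiating the means gives
\[
 \tau\theta_j'=-\int_{\mathbb R}\varphi_x(\Sigma-u_jF)
 +\int_{\mathbb R}\rho\dot\varphi\,\bigl(E-E_j-u_j(u-u_j)\bigr).
\]
Since $\vartheta\ge c$, we obtain $f_j\le C$ and
\begin{equation}\label{eq:fj}
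 |f_{j+1}-f_j|\le C\min\Bigl\{1,\frac\delta\vartheta\Bigr\},\qquad
 |f_j'|\le\frac C{\tau\vartheta}
 \Bigl(\int_I|G|+\omega\int_I|F|+m_I\omega\delta\Bigr).
\end{equation}

\emph{Step 3: telescoping.} By \eqref{eq:Qj},
\begin{equation}\label{eq:telescope}
 F_nf_n=F_1f_1+\ddt\sum_{j<n}(Q_{j+1}-Q_j)f_j+\sum_{j<n}R_j,
\end{equation}
where
$R_j=F_{j+1}(f_{j+1}-f_j)-(Q_{j+1}-Q_j)f_j'-(e_{j+1}-e_j)f_j$. In the middle
term the factor $\tau$ cancels, and \eqref{eq:Qbounds}--\eqref{eq:fj} give
\begin{equation}\label{eq:Rj}
 r|R_j|\le C\Bigl[\min\Bigl\{1,\frac\delta\vartheta\Bigr\}\int_I|F|
 +\frac\omega\vartheta\Bigl(\int_I|G|+\omega\int_I|F|+m_I\omega\delta\Bigr)
 +m_I\omega^2\Bigr].
\end{equation}
Put $\Xi=\sqrt{D+H}$ and $Z=\int_I\Xi$. We claim that
\begin{equation}\label{eq:claim}
 r|R_j|\le CZ^2 .
\end{equation}
The definitions of $D$ and $H$ give
\[
 |F|\le C\theta^{(\alpha-1)/2}\Xi,\qquad|G|\le C\theta^{\alpha/2}\Xi,\qquad
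 |u_x|\le C\theta^{(1-\alpha)/2}\Xi,\qquad|(\theta^{1+\alpha/2})_x|\le C\Xi .
\]
In particular $\int_I|F|+\osc_I\theta\le CZ$. Also, by \eqref{eq:moments},
\[
 \omega^2\le4\int_I|uu_x|\le C\int_I\frac{|uF|}\nu
 +C\int\rho\theta^{1-\alpha}|u|\le C(1+Z),
\]
so $\delta\le C(1+Z)$. Finally, $m_I\vartheta\le\int\rho\theta\le C$.

Suppose first that $Z\ge\vartheta^{1+\alpha/2}$. Then $Z\ge c$ and
$\max_I\theta^{1+\alpha/2}\le CZ$. Hence $\omega^2+\delta\le CZ$ and
$\int_I|G|\le CZ^{3/2}$, and every term in \eqref{eq:Rj} is at most $CZ^2$.

Suppose next that $Z\le\vartheta^{1+\alpha/2}$. Then
$\max_I\theta\le C\vartheta$, $\delta\le C\vartheta^{1+\alpha/2}$ and
$\omega\le C\vartheta$. Moreover,
\[
 \omega\int_I|F|\le CZ^2,\qquad\omega\int_I|G|\le C\vartheta^{1/2}Z^2,\qquad
 m_I\omega^2\le C\vartheta^{-\alpha}Z^2 .
\]
The first term of \eqref{eq:Rj} is at most
$\vartheta^{-1}(\osc_I\theta+\omega^2)\int_I|F|\le CZ^2$. The other terms are
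bounded by $CZ^2$ directly from these inequalities. This proves
\eqref{eq:claim}.

\emph{Step 4: summation.} By the Cauchy--Schwarz inequality,
\[
 \sum_j|R_j|\le C\sum_j2^j\Bigl(\int_{I_j}\Xi\Bigr)^2
 \le C\sum_j2^{j/2}\int_{I_j}|x-x_*|^{1/2}\Xi^2\le C\int\Xi^2 .
\]
Also $|F_1f_1|\le C\norm\Xi$. Both bounds are integrable in time, by
\eqref{eq:basic} and \eqref{eq:moments}. For the differentiated sum in
\eqref{eq:telescope}, let $L_*=\log(2/|x-x_*|)$. Where $\rho>|x-x_*|^{-1/2}$ we
have $L_*\le C\log(e+\rho)$, and elsewhere $\rho L_*^2$ has an integrable
majorant. By \eqref{eq:Qbounds} and \eqref{eq:basic},
\[
 \sum_j|Q_j|\le C\int\rho|u|L_*
 \le C\Bigl(1+\int\rho\log^2(e+\rho)\Bigr)^{1/2}\le C\sqrt{\log(e+\rho^*)} .
\]
Integrate \eqref{eq:telescope} in time and let $n\to\infty$. Since $F$, $u$ and
$\theta$ are continuous, $F_nf_n\to(F/\nu)(x_*)$ uniformly in time.
\end{proof}

\begin{proposition}[Density bounds]\label{prop:density}
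We have $c\min\rho_0\le\rho\le C$ on $[0,1]\times[0,T]$.
\end{proposition}

\begin{proof}
As $p\ge0$, \eqref{eq:logrho} and Proposition~\ref{prop:trace} give
$\log\rho^*\le C+C\sqrt{\log(e+\rho^*)}$. Hence $\rho^*\le C$. Then
$\int_0^T\norm{p/\nu}_\infty\dd t\le C$ by \eqref{eq:moments}, and
\eqref{eq:logrho} gives the lower bound.
\end{proof}

\section{Derivative estimates at arbitrary temperature}\label{sec:derivative}

\subsection{Positive density}

In this subsection the constants may also depend on $\min\rho_0$ and on the
$H^2$ norms of the data. Thus $c\le\rho\le C$ and $\theta\ge c$.

\begin{lemma}[Exponential integrability]\label{lem:exp}
There is $\eps\ge c$ such that
$\sup_{[0,T]}\bigl(\norm u_\infty+\int e^{\eps\theta}\bigr)\le C$.
\end{lemma}

\begin{proof}
By \eqref{eq:moments}, $\iint\theta^4\le C$. For $k\ge\norm{u_0}_\infty$, test
the momentum equation with $(u-k)_+$ and use the embedding
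$L^\infty L^2\cap L^2H^1_0\subset L^6$. With $V(k)$ the measure of $\{u>k\}$ in
space-time, this gives
\[
 \Bigl(\iint(u-k)_+^6\Bigr)^{1/3}\le C\iint_{\{u>k\}}\theta^2\le CV(k)^{1/2}.
\]
So $V(k')\le C(k'-k)^{-6}V(k)^{3/2}$ for $k'>k$, and the usual iteration gives
$u\le C$. The same argument applies to $-u$.

Now let $\phi=e^{\eps(\theta-\bt)}$ and
$\Phi=(1+2\eps u^2)\phi-\eps(\theta-\bt)$, with $2\eps\sup u^2\le1$. Then
$\nabla\Phi(z_b)=0$, $\Phi\ge\phi/2$, and
\[
 2\eps\phi\le\Phi_{uu}-\Phi_\theta\le C\phi,\qquad
 \Phi_{u\theta}=4\eps^2u\phi,\qquad\Phi_{\theta\theta}\ge\eps^2\phi .
\]
For small $\eps$ it follows that $\mathfrak q_\Phi\ge c\phi(F^2+G^2)$. By
\eqref{eq:Phi}, \eqref{eq:R-split} and Young's inequality,
\[
 \ddt\int\rho\Phi\le C\int\frac{\phi p^2}\nu
 \le C\norm\theta_\infty^2\int\rho\Phi .
\]
Gronwall's inequality and \eqref{eq:moments} complete the proof.
\end{proof}

Put $\Theta=2+\sup_{[0,1]\times[0,T]}\theta$. The constants below do not depend
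on $\Theta$.

\begin{lemma}[H\"older estimate]\label{lem:holder}
There is $\gamma\in[c\Theta^{-\alpha},\frac12]$ such that
$|u(x,t)-u(x',t)|\le C\Theta|x-x'|^\gamma$ for all $x,x'$ and $t$.
\end{lemma}

\begin{proof}
Use the mass coordinate $y=\int_0^x\rho\in[0,m]$, which is uniformly
bi-Lipschitz in $x$. The function $\psi=\int_0^yu_0\dd y+\int_0^tF\dd t$
satisfies
\[
 \psi_y=u,\qquad\psi_t=A\psi_{yy}-p,\qquad A=\rho\nu .
\]
Here $A_-\le A\le A_+$, with $A_-=c$ and $A_+=C\Theta^\alpha$. Extend
$\psi,A,p$ evenly across $y=0$ and $y=m$. Since $u$ vanishes there, $\psi$
becomes a periodic classical solution.

For $y_1\le y_2\le y_3$, put $s=y_2-y_1$, $r=y_3-y_2$, and
\[
 \Delta=r\psi(y_1)+s\psi(y_3)-(s+r)\psi(y_2)
 =\int_{y_1}^{y_2}\!\!\int_{y_2}^{y_3}\bigl(u(y')-u(y)\bigr)\dd y'\dd y .
\]
Let $\mathcal L=\partial_t-\sum_{i=1}^3A(y_i,t)\partial_{y_i}^2$. The
coefficient of each $\psi(y_k)$ is affine and independent of $y_k$. Hence
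$|\mathcal L\Delta|\le(s+r)\sup p\le C\Theta(s+r)$.

Take $\gamma=A_-/(2A_+)$ and $b=sr(s+r)^\gamma$. Then
\[
 \partial_{y_2}^2b=-2(s+r)^\gamma,\qquad
 \partial_{y_1}^2b\le2\gamma r(s+r)^{\gamma-1},\qquad
 \partial_{y_3}^2b\le2\gamma s(s+r)^{\gamma-1},
\]
so $\mathcal Lb\ge A_-(s+r)^\gamma$. On the region $s+r\le1$ we therefore have
$\mathcal L(\pm\Delta-C_1\Theta b)<0$ for a large constant $C_1$. On the
parabolic boundary, $|\Delta|\le C_1\Theta b$ as well. Indeed, both sides vanish
if $sr=0$, the case $s+r=1$ follows from $|u|\le C$, and the case $t=0$ follows
because $u_0$ is Lipschitz. By periodicity and the maximum principle,
$|\Delta|\le C_1\Theta b$ throughout.

Divide by $sr$ and let either $s$ or $r$ tend to zero. This shows that, on any
interval of length $l\le1$, the mean of $u$ differs from each endpoint value by
at most $C_1\Theta l^\gamma$.
\end{proof}

\begin{proposition}\label{prop:positive}
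Under \eqref{eq:standing}, estimate \eqref{eq:goal} holds with a constant that
may depend on $\min\rho_0$.
\end{proposition}

\begin{proof}
Let $N$ denote absolute exponents that may change from line to line. Put
$\mathcal A=\int(\frac12\nu u_x^2-pu_x+\frac12G^2)$. We have
$|u_x|\le C(|F|+\Theta)$ and
\[
 -\frac12\int u_xG^2=\int uGG_x=\int uG(\rho\dot\theta-Fu_x).
\]
Hence \eqref{eq:first-u}, \eqref{eq:first-theta} and Young's inequality give
\begin{equation}\label{eq:A}
 \mathcal A'+c\bigl(\norm{F_x}^2+\norm{\dot\theta}^2\bigr)
 \le C\Theta^N\int(1+F^4+G^2).
\end{equation}
Let $v$ be the piecewise linear interpolant of $u(\cdot,t)$ on the mesh of size
$1/n$. Then $|v_x|\le Cn$, and $|u-v|\le C\Theta n^{-\gamma}$ by
Lemma~\ref{lem:holder}. Since
\[
 \int\frac{F^4}\nu=\int F^3\Bigl(v_x-\frac p\nu\Bigr)-3\int(u-v)F^2F_x,
\]
Young's inequality gives
$\int F^4\le C\Theta^N\bigl(n^4+n^{-2\gamma}\norm{F_x}^2\bigr)$. We can choose
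$n$ with
\[
 \log n\le C\gamma^{-1}\log\Theta\le C\Theta^\alpha\log\Theta
\]
so that the term containing $F_x$ is absorbed in \eqref{eq:A}. As
$\iint G^2\le C\Theta^\alpha$, integration yields
\begin{equation}\label{eq:H1}
 \sup_{[0,T]}\norm{(u_x,\theta_x)}^2\le K:=C\Theta^Nn^4 .
\end{equation}
We may assume $K\ge2$. At a time when $\theta$ attains its supremum,
$\theta\ge\Theta-3$ on an interval of length $1/K$. Lemma~\ref{lem:exp} gives
$e^{\eps\Theta}\le CK$, that is,
\[
 \Theta\le C\Theta^\alpha\log\Theta .
\]
Since $\alpha<1$, we conclude that $\Theta\le C$. The right side of
\eqref{eq:H1} is then bounded too.

Now take $w_1=w_2=1$ in \eqref{eq:form}. By \eqref{eq:H1} and
$\norm b_\infty^2\le2\norm b\norm{b_x}$,
\begin{equation}\label{eq:garding-positive}
 \fa(a,b)\ge c\norm{(a_x,b_x)}^2
 -C\norm b_\infty\bigl(\norm{(a_x,b_x)}+\norm b_\infty\bigr)
 \ge\frac c2\norm{(a_x,b_x)}^2-C\int\rho b^2 .
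\end{equation}
By \eqref{eq:anchor}, $\norm{(F,G)}_\infty^2\le C(1+\Bcal)$. Thus
\eqref{eq:second} gives
$\Bcal'+c\norm{(\dot u_x,\dot\theta_x)}^2\le C(1+\Bcal)$, and \eqref{eq:goal}
follows.
\end{proof}

\subsection{Estimates uniform near vacuum}

Assume now that $0<\alpha\le\min\{\frac14,\kappa^2/(\kappa+\mu)^2\}$. Put
\[
 k=\frac{\kappa+\mu}{2\kappa}=\frac{1+\lambda^{-1}}2,\qquad\gamma=\alpha^2,\qquad
 \Lambda=\frac{\alpha+\gamma k}2,\qquad
 w_1=\theta^\gamma,\qquad w_2=\Lambda\theta^{\gamma-1}.
\]
Then $\alpha k^2\le\frac14$ and $\frac\alpha2\le\Lambda\le\frac14$. For
$a,b\in H^1_0$, write $\phi=b/\theta$ and
\begin{gather*}
 \xi=(\xi_1,\dots,\xi_6)=\Bigl(a_x,\ \phi u_x,\ \frac{a\theta_x}\theta,\
 \sqrt\theta\,\phi_x,\ \frac{\phi\theta_x}{\sqrt\theta},\
 \frac{au_x}{\sqrt\theta}\Bigr),\\
 N_1=\int\rho w_1\dot\theta\phi^2,\qquad
 N_2=\int\rho w_1\frac{\dot\theta}\theta a^2,\qquad
 N_3=\int\rho w_1\dot u\,a\phi .
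\end{gather*}

\begin{lemma}[Weighted coercivity]\label{lem:coercive}
For any strong solution, with or without vacuum, and all $a,b\in H^1_0$,
\[
 \fa(a,b)+\frac{\Lambda(1-\gamma)}2N_1+\frac\gamma{2\lambda}N_2-\gamma kN_3
 \ge c\int w_1\nu|\xi|^2
 -C\Bigl\|\frac p\nu\Bigr\|_\infty\int\rho(w_1a^2+w_2b^2),
\]
where $c$ and $C$ depend only on $R$, $\alpha$ and $\lambda$.
\end{lemma}

\begin{proof}
Write $\simeq$ for equality up to terms bounded by
$C\int w_1p\,(|\phi|+|a|/\sqrt\theta)|\xi|$. We have
$F^\sharp=\nu(\xi_1+\alpha\xi_2)-p\phi$ and
$G^\sharp=\lambda\nu\sqrt\theta\,(\xi_4+(1+\alpha)\xi_5)$. Hence
\[
 \fa\simeq\int w_1\nu\Bigl[(\xi_1+\alpha\xi_2)(\xi_1+\gamma\xi_3)
 +\Lambda\lambda\bigl(\xi_4+(1+\alpha)\xi_5\bigr)(\xi_4+\gamma\xi_5)
 -\Lambda(2\xi_1\xi_2+\alpha\xi_2^2)\Bigr].
\]
Insert \eqref{eq:FG} in the $N_i$ and integrate by parts:
\begin{align*}
 N_1&\simeq\int w_1\nu\bigl[\xi_2^2-\lambda(2\xi_4\xi_5+\gamma\xi_5^2)\bigr],\\
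 N_2&\simeq\int w_1\nu\bigl[\xi_6^2-2\lambda\xi_1\xi_3
 +\lambda(1-\gamma)\xi_3^2\bigr],\\
 N_3&\simeq-\int w_1\nu\bigl[\xi_1\xi_2+\xi_4\xi_6+\gamma\xi_2\xi_3\bigr].
\end{align*}
In the stated combination the terms $\xi_1\xi_2$ and $\xi_1\xi_3$ cancel. What
remains is $\int w_1\nu(\xi_1^2+q_1+q_2)$, where
\begin{align*}
 q_1&=\frac\Lambda2(1-\gamma-2\alpha)\xi_2^2+2\gamma\Lambda\xi_2\xi_3
 +\frac{\gamma(1-\gamma)}2\xi_3^2,\\
 q_2&=\Lambda\lambda\Bigl[\xi_4^2+\alpha(1+2\alpha)\xi_4\xi_5
 +\frac{\alpha^2(1+\alpha)^2}2\xi_5^2\Bigr]
 +\gamma k\xi_4\xi_6+\frac\gamma{2\lambda}\xi_6^2 .
\end{align*}
The form $q_1$ is positive definite, because
\[
 4\gamma\Lambda\le\tfrac1{16}<\tfrac{15}{16}\cdot\tfrac7{16}
 \le(1-\gamma)(1-\gamma-2\alpha).
\]
Completing the squares in $\xi_5$ and $\xi_6$ in $q_2$ leaves $\xi_4^2$ with the
coefficient
\[
 \frac\lambda2\Bigl[\Lambda\frac{1-2\alpha^2}{(1+\alpha)^2}-\alpha^2k^2\Bigr]
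 \ge\frac{\lambda\alpha}2\Bigl[\frac12\cdot\frac78\cdot\frac{16}{25}-\frac14\Bigr]>0 .
\]
So $q_2$ is positive definite as well. The discarded terms are handled by
Young's inequality and the identity
$p^2(\phi^2+a^2/\theta)=Rp\rho(\theta\phi^2+a^2)$.
\end{proof}

\begin{proposition}\label{prop:vacuum}
For these $\alpha$, estimate \eqref{eq:goal} holds with a constant that depends
only on the quantities listed in Section~\ref{sec:interaction} and on
$\norm{g_1}+\norm{g_2}$.
\end{proposition}

\begin{proof}
We know that $\theta\ge c$, $\rho\le C$, and that \eqref{eq:moments} holds. Take
$(a,b)=(\dot u,\dot\theta)$. Then $N_2=N_3$, so
\[
 \frac{\Lambda(1-\gamma)}2N_1+\frac\gamma{2\lambda}N_2-\gamma kN_3
 =\frac{\Lambda(1-\gamma)}2N_1-\frac\gamma2N_2
 =-\frac12\int\rho(\dot w_1a^2+\dot w_2b^2).
\]
Thus Lemma~\ref{lem:coercive} accounts exactly for the cubic terms in
\eqref{eq:second}. The last integral in \eqref{eq:second} is at most
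$C\int w_1|u_x|(|F|+|G|/\sqrt\theta)|\xi|$. Since $w_1/\nu\le C$,
\[
 \Bcal'+c\int w_1\nu|\xi|^2
 \le C\norm\theta_\infty\Bcal+C\norm{u_x}^2\norm{(F,G)}_\infty^2 .
\]
From $Fu_x\ge-p^2/(4\nu)$ and \eqref{eq:moments},
\[
 \int|Fu_x|\le\int Fu_x+\int\frac{p^2}{2\nu}
 \le-\int\rho u\dot u+C\le C(1+\sqrt\Bcal).
\]
Also $\int\rho|\dot\theta|\le C\sqrt\Bcal$, and
$\norm\theta_\infty\le\bt+C\norm G_\infty$. By \eqref{eq:anchor},
\[
 \norm{(F,G,\theta)}_\infty\le C(1+\sqrt\Bcal).
\]
Finally, $|u_x|\le C(\sqrt H+\theta)$, so
$\norm\theta_\infty+\norm{u_x}^2$ is bounded in $L^1(0,T)$. Gronwall's
inequality bounds $\Bcal$, and hence $F$, $G$ and $\theta$. Since
$\dot u_x=\xi_1$ and $\dot\theta_x=\sqrt\theta(\xi_4+\xi_5)$, this proves
\eqref{eq:goal}.
\end{proof}

\section{High-temperature closure}\label{sec:high}

Assume \eqref{eq:range} and \eqref{eq:size}. Put
\[
 h=\max\{1,\bt^{1-\alpha}\},\qquad\eps=\bt^{-\eta},\qquad
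 \eta=\min\{1,\ 2\alpha-1,\ \beta-|\alpha-1|\}>0 .
\]
For $\bt\ge1$,
\begin{equation}\label{eq:eps}
 \max\bigl\{h^2\bt^{\alpha-\beta-1},\ \bt^{1-\alpha-\beta},\
 \bt^{1-2\alpha},\ h^2\bt^{-1}\bigr\}\le\eps .
\end{equation}
We use the normalized quantities
\[
 U=\frac{\norm{u_x}}h,\qquad V=\frac{\norm{\theta_x}}\bt,\qquad
 X=\frac{\norm{\sqrt\rho\,\dot u}}{\bt^\alpha h},\qquad
 Y=\frac{\norm{\sqrt\rho\,\dot\theta}}{\bt^{\beta+1}} .
\]

\begin{proposition}\label{prop:high}
There are $M,L\ge K_0$ and $\Theta_0$, depending only on
$R,\mu,\kappa,\alpha,\beta,K_0$, with the following property. If
$\bt\ge\Theta_0$ and
\begin{equation}\label{eq:boot}
 \rho\le2M,\qquad U\le2L,\qquad V\le\eps^{1/4}\qquad\text{on }[0,T],
\end{equation}
then $\rho\le M$, $U\le L$ and $V\le\frac12\eps^{1/4}$ on $[0,T]$. Moreover,
\eqref{eq:goal} holds with a constant independent of $T$ and $\min\rho_0$.
\end{proposition}

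\begin{proof}
We fix $M$ first, then $L$, and then $\Theta_0$. The constants $C_0$ may depend
on $M$, and the constants $c,C$ on $M$ and $L$. None of them depends on $\bt$ or
$T$. For large $\bt$ we have $|\theta-\bt|\le\bt V\le\bt/2$. The initial
relative entropy is at most $C_0\bt$, so \eqref{eq:entropy} gives
\begin{equation}\label{eq:U-int}
 \int_0^Th^2U^2\dd t\le C_0\bt^{1-\alpha}\le C_0h .
\end{equation}
By \eqref{eq:anchor} and \eqref{eq:eps},
\begin{equation}\label{eq:high-flux}
\begin{gathered}
 \norm F\le C\bt^\alpha h,\qquad\norm F_\infty\le C_0\bt^\alpha h(1+X),\\
 \norm{u_x}_\infty\le C_0h(1+X),\qquad
 \norm G_\infty\le C\bt^{\beta+1}(Y+\eps U).
\end{gathered}
\end{equation}
Put $X_1=\norm{\dot u_x}/h$, $Y_1=\norm{\dot\theta_x}/\bt$, and
$\Jcal=\int_0^TUY_1\dd t$. Note that $\norm{\dot\theta}_\infty\le\bt Y_1$.

\emph{Step 1: first derivatives.} Divide \eqref{eq:first-u} by
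$\bt^\alpha h^2$. Its right side is then at most
\[
 CUY_1+C_0hU^2(1+X)
 \le CUY_1+C_0hU^2+\tfrac12\bt^\alpha X^2+C\bt^{-\alpha}h^2U^2 .
\]
Divide \eqref{eq:first-theta} by $\bt^{2\beta+2}$. Its dissipation is at least
$c\bt^\beta Y^2$, and its right side is at most
\[
 C\eps UY_1+ChUV(Y+\eps U)
 \le C\eps UY_1+\tfrac c2\bt^\beta Y^2+C\bt^{-\beta}h^2U^2+C\eps hU^2 .
\]
Integrate, using \eqref{eq:eps}, \eqref{eq:U-int}, $U(0)\le K_0$ and
$V(0)\le K_0\eps$. We obtain
\begin{align}
 \sup U^2+\int_0^T\bt^\alpha X^2\dd t&\le C_0+C(\eps+\Jcal),\label{eq:U}\\
 \sup V^2+\int_0^T\bt^\beta Y^2\dd t&\le C\eps(1+\Jcal).\label{eq:V}
\end{align}

\emph{Step 2: material derivatives.} Take the constant weights
$w_1=\eps\bt^{-\alpha}h^{-2}$ and $w_2=\bt^{-\beta-2}$. For $a,b\in H^1_0$,
write $a_1=\norm{a_x}/h$ and $b_1=\norm{b_x}/\bt$. Estimating the three terms of
\eqref{eq:form} in turn gives, for large $\bt$,
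\begin{equation}\label{eq:garding-high}
 \fa(a,b)\ge\eps(ca_1^2-Ca_1b_1)+(c-CV)b_1^2-C\eps b_1(a_1+b_1)
 \ge\frac c2(\eps a_1^2+b_1^2).
\end{equation}
This uses only \eqref{eq:boot}. Now $\Bcal=\eps\bt^\alpha X^2+\bt^\beta Y^2$. By
\eqref{eq:high-flux}, the right side of \eqref{eq:second} is at most
\[
 C\eps hU(1+X)(X_1+Y_1)+ChU(Y+\eps U)Y_1 .
\]
Young's inequality gives
\[
 \Bcal'+c(\eps X_1^2+Y_1^2)
 \le Ch^2U^2\bigl(\eps+(\bt^{-\alpha}+\bt^{-\beta})\Bcal\bigr).
\]
Divide by $\Bcal+\eps h$. By \eqref{eq:eps} and \eqref{eq:U-int}, the new right
side has time integral at most $C$. By \eqref{eq:size}, $\Bcal(0)\le\bt^C$.
Therefore
\begin{equation}\label{eq:logB}
 \sup\log\Bigl(1+\frac\Bcal{\eps h}\Bigr)
 +\int_0^T\frac{\eps X_1^2+Y_1^2}{\Bcal+\eps h}\dd t\le C\log\bt .
\end{equation}
Next, \eqref{eq:U} and \eqref{eq:V} give
$\int_0^T\Bcal\dd t\le C\eps(1+\Jcal)$. By the Cauchy--Schwarz inequality,
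\[
 \Jcal^2\le C\log\bt\int_0^TU^2(\Bcal+\eps h)\dd t\le C\eps(1+\Jcal)\log\bt .
\]
Hence $\Jcal\to0$ as $\bt\to\infty$, uniformly in $T$. Choose
$L^2=\max\{C_0+1,K_0^2\}$, with $C_0$ from \eqref{eq:U}. For large $\bt$,
\eqref{eq:U} and \eqref{eq:V} give $U\le L$ and $V\le\frac12\eps^{1/4}$. Estimate
\eqref{eq:goal} follows from \eqref{eq:logB}.

\emph{Step 3: the density.} We use the flux anchor of \cite{LLS} and the argument
of Zlotnik \cite{Zl}. Since $\int u_x=0$, the stress $F$ takes the value
$-\int p\nu^{-1}/\int\nu^{-1}$ at some point. This value is bounded by a constant
times $m\bt$, independently of $M$. As $F_x=\rho\dot u$, equation
\eqref{eq:logrho} gives, along each particle path,
\[
 \ddt\log\rho\le\bt^{1-\alpha}(C_1-c_1\rho)+ChX
 \le\bt^{1-\alpha}(C_1+1-c_1\rho)+Ch^2\bt^{\alpha-1}X^2 .
\]
Here $c_1$ and $C_1$ depend only on $R,\mu,\alpha,K_0$. We may thus fix
$M=2\max\{K_0,(C_1+1)/c_1\}$ at the outset. By \eqref{eq:eps} and \eqref{eq:U},
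the last term has time integral at most $C\eps$. On any time interval where
$\rho\ge M/2$, the quantity $\log\rho$ therefore increases by at most $C\eps$.
Hence $\rho\le\frac M2e^{C\eps}\le M$ for large $\bt$.
\end{proof}

\section{Construction, continuation and uniqueness}\label{sec:construction}

We use the standard local theory, which goes back to \cite{Tani}. It is proved
in the present class in \cite[Lemma~6.2]{LLS}, by an argument that uses neither
the restrictions on the exponents nor the closeness of $\theta_0$ to $\bt$.

\begin{lemma}[Local solution]\label{lem:local}
If \textup{(H1)} and \textup{(H2)} hold and $\min\rho_0>0$, then there is a
unique strong solution with positive density on some time interval. The length
of this interval is bounded below in terms of the physical constants, the $H^2$
norms of the data, $\min\rho_0$ and $\min\theta_0$.
\end{lemma}

The following lemma is the counterpart of \cite[Section~5]{LLS}.

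\begin{lemma}[Finite-time higher-order estimates]\label{lem:higher}
If a strong solution with positive density satisfies \eqref{eq:goal}, then
\[
 \sup_{[0,T]}\norm{(\rho,u,\theta)}_{H^2}
 +\int_0^T\norm{(u,\theta)}_{H^3}^2\dd t\le C,\qquad
 \min\rho\ge c\min\rho_0 .
\]
The constants depend only on the physical constants, $T$, $\norm{\rho_0}_{H^2}$
and the bound in \eqref{eq:goal}.
\end{lemma}

\begin{proof}
By \eqref{eq:FG}, $F$ is bounded in $L^\infty H^1$. Thus $u_x=(F+p)/\nu$ is
bounded, which gives the lower bound for $\rho$. Then $G$ is bounded in
$L^\infty H^1$, and so is $\theta_x$. It follows that
$\norm{u_{xx}}\le C(1+\norm{\rho_x})$. The continuity equation gives
\[
 \ddt\norm{\rho_x}^2\le C\norm{\rho_x}^2+C\norm{u_{xx}}\norm{\rho_x},
\]
so $\rho_x$ and $u_{xx}$ are bounded in $L^\infty L^2$. Using \eqref{eq:FG}
again, $\norm{(F,G)}_{H^2}\le C(1+\norm{(\dot u_x,\dot\theta_x)})$. Hence
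\[
 \norm{(u,\theta)}_{H^3}
 \le C\bigl(1+\norm{(\dot u_x,\dot\theta_x)}+\norm\rho_{H^2}\bigr).
\]
Finally,
$\ddt\norm\rho_{H^2}^2\le C\norm\rho_{H^2}^2+C\norm{u_{xxx}}\norm\rho_{H^2}$,
and Gronwall's inequality completes the proof.
\end{proof}

\begin{lemma}[Uniqueness]\label{lem:unique}
Let $(\rho,u,\theta)$ be a strong solution on $[0,T]$, with vacuum allowed.
Suppose that there are weights $w_1,w_2$, a constant $c>0$ and
$g\in L^1(0,T)$ such that, for almost every $t$ and all $a,b\in H^1_0$,
\begin{equation}\label{eq:garding}
 \fa(a,b)\ge c\norm{(a_x,b_x)}^2-g(t)\int\rho(a^2+b^2).
\end{equation}
Then it is the only strong solution with its initial data.
\end{lemma}

\begin{proof}
Let a second strong solution $(\tilde\rho,\tilde u,\tilde\theta)$ agree with the
first at a time $t_0<T$. It suffices to show that they agree shortly after
$t_0$. Let $\Xi(\cdot,t)$ send the position of a particle in the first flow to
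its position in the second, both flows starting at $t_0$. Put
\[
 a=\tilde u\circ\Xi-u,\qquad b=\tilde\theta\circ\Xi-\theta,\qquad j=\Xi_x-1 .
\]
Then $\tilde\rho\circ\Xi=\rho/(1+j)$ and $j_t+uj_x=a_x-ju_x$. Moreover,
\[
 \rho\dot a=(\tilde F-F)_x,\qquad
 \rho\dot b=(\tilde G-G)_x+\tilde F(u_x+a_x)-Fu_x,
\]
where
\[
 \tilde F=\frac{\mu(\theta+b)^\alpha(u_x+a_x)-R\rho(\theta+b)}{1+j},\qquad
 \tilde G=\frac{\kappa(\theta+b)^\beta(\theta_x+b_x)}{1+j}.
\]
Both solutions are continuous in time with values in $C^1[0,1]$. Hence $a_x$,
$b$, $b_x$ and $j$ tend to zero uniformly as $t\downarrow t_0$. By Taylor's
formula, the three quantities
\[
 \tilde F-F-F^\sharp,\qquad\tilde G-G-G^\sharp,\qquad
 \tilde F(u_x+a_x)-Fu_x-u_xF^\sharp-Fa_x
\]
are bounded by $C|j|+o(1)(|a_x|+|b_x|+|b|)$.

Test the equations with $w_1a$, $w_2b$ and $j$. Near $t_0$, the $o(1)$ terms are
absorbed by \eqref{eq:garding}. The quantity
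$\mathcal Z=\int\rho(w_1a^2+w_2b^2)+\norm j^2$ therefore satisfies
\[
 \mathcal Z'\le C\bigl(1+|g|+\norm{\dot\theta}_\infty\bigr)\mathcal Z,
\]
and the same estimate controls $\norm{(a_x,b_x)}^2$ in $L^1$ in time. Since
$\mathcal Z(t_0)=0$, we get $a=b=j=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}\textup{(a)} and
Proposition~\ref{prop:criterion}]
Suppose that the maximal solution of Lemma~\ref{lem:local} has a finite lifespan
$T^*$, and that \eqref{eq:standing} holds up to $T^*$.
Proposition~\ref{prop:positive} and Lemma~\ref{lem:higher} bound its $H^2$ norm
from above, and $\rho$ and $\theta$ from below, uniformly on $[0,T^*)$. By
Lemma~\ref{lem:local} it extends past $T^*$, which is a contradiction. Uniqueness
follows from \eqref{eq:garding-positive} and Lemma~\ref{lem:unique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}\textup{(b)} and Theorem~\ref{thm:B}]
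As in \cite{LLS}, replace $\rho_0$ by $\rho_0+\delta$ with $0<\delta<1$. Then
(H3) holds with
\[
 g_1^\delta=\frac{\sqrt{\rho_0}\,g_1-R\delta\theta_{0x}}{\sqrt{\rho_0+\delta}},
 \qquad
 g_2^\delta=\frac{\sqrt{\rho_0}\,g_2-R\delta\theta_0u_{0x}}{\sqrt{\rho_0+\delta}} .
\]
These functions are bounded in $L^2$ uniformly in $\delta$. In the setting of
Theorem~\ref{thm:B}, the new data satisfy \eqref{eq:size} with $K_0+2$ in place
of $K_0$ once $\bt$ is large.

In the first case, Proposition~\ref{prop:vacuum} gives \eqref{eq:goal}. In the
second, \eqref{eq:boot} holds strictly at $t=0$, and
Proposition~\ref{prop:high} propagates it by continuity and gives
\eqref{eq:goal}. By Lemmas~\ref{lem:local} and \ref{lem:higher}, the approximate
solutions are global. On each finite interval they are bounded in $L^\infty H^2$
uniformly in $\delta$, with $u^\delta,\theta^\delta$ bounded in $L^2H^3$. The
equations and \eqref{eq:goal} bound their time derivatives in $L^2H^1$.

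By the Aubin--Lions lemma, a subsequence converges in $C([0,T];H^1)$ for every
$T$, and the material derivatives converge weakly in $L^2H^1_0$. The limit solves
\eqref{eq:NSF}--\eqref{eq:data} and inherits all the bounds, including those
stated in Theorem~\ref{thm:B}. The velocity and temperature belong to
$L^2H^3\cap H^1(0,T;H^1)\subset C([0,T];H^2)$. The density solves a linear
transport equation with velocity in $L^2H^3$, so it belongs to $C([0,T];H^2)$,
and then $\rho_t\in C([0,T];H^1)$. The limit is thus a global strong solution.

It remains to verify \eqref{eq:garding} for the limit. In Theorem~\ref{thm:A}(b)
it follows from Lemma~\ref{lem:coercive}, because
\[
 |N_1|+|N_2|+|N_3|\le C\norm{(\dot u,\dot\theta)}_\infty\int\rho(a^2+b^2)
\]
and $\dot u,\dot\theta\in L^2(0,T;L^\infty)$. In Theorem~\ref{thm:B} the limit
satisfies \eqref{eq:boot}, so \eqref{eq:garding-high} applies.
Lemma~\ref{lem:unique} gives uniqueness in both cases.
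\end{proof}

\begin{thebibliography}{99}\small

\bibitem{CC} S. Chapman, T.G. Cowling, \emph{The Mathematical Theory of
Non-uniform Gases}, 3rd ed., Cambridge University Press, 1970.

\bibitem{KS} A.V. Kazhikhov, V.V. Shelukhin, Unique global solution with respect
to time of initial-boundary value problems for one-dimensional equations of a
viscous gas, J. Appl. Math. Mech. 41 (1977) 273--282.

\bibitem{PZ} R. Pan, W. Zhang, Compressible Navier--Stokes equations with
temperature dependent heat conductivity, Commun. Math. Sci. 13 (2015) 401--425.

\bibitem{WZ} H. Wen, C. Zhu, Global classical large solutions to Navier--Stokes
equations for viscous compressible and heat-conducting fluids with vacuum, SIAM
J. Math. Anal. 45 (2013) 431--468.

\bibitem{Li} J. Li, Global well-posedness of the one-dimensional compressible
Navier--Stokes equations with constant heat conductivity and nonnegative density,
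SIAM J. Math. Anal. 51 (2019) 3666--3693.

\bibitem{JK} H.K. Jenssen, T.K. Karper, One-dimensional compressible flow with
temperature dependent transport coefficients, SIAM J. Math. Anal. 42 (2010)
904--930.

\bibitem{LYZZ} H. Liu, T. Yang, H. Zhao, Q. Zou, One-dimensional compressible
Navier--Stokes equations with temperature dependent transport coefficients and
large data, SIAM J. Math. Anal. 46 (2014) 2185--2228.

\bibitem{WaZh} T. Wang, H. Zhao, One-dimensional compressible heat-conducting gas
with temperature-dependent viscosity, Math. Models Methods Appl. Sci. 26 (2016)
2237--2275.

\bibitem{SZZ} Y. Sun, J. Zhang, X. Zhao, Nonlinearly exponential stability for
the compressible Navier--Stokes equations with temperature-dependent transport
coefficients, J. Differential Equations 286 (2021) 676--709.

\bibitem{WangZhang} H. Wang, R. Zhang, Initial and initial boundary value
problems for the Navier--Stokes equations with temperature-dependent transport
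coefficients and large data, arXiv:2609.24435 (2026).

\bibitem{LLS} Y. Li, P. Lu, Z. Shang, Global strong solutions to the 1D full
compressible Navier--Stokes equations with temperature-dependent coefficients and
vacuum, arXiv:2610.04894 (2026).

\bibitem{Chen} H. Chen, Global strong solution to one-dimensional full
compressible Navier--Stokes equations with temperature-dependent transport
coefficients, arXiv:2612.30955 (2026).

\bibitem{Glimm} J. Glimm, Solutions in the large for nonlinear hyperbolic systems
of equations, Comm. Pure Appl. Math. 18 (1965) 697--715.

\bibitem{Bony} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles
discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, Journ\'ees
\'Equations aux D\'eriv\'ees Partielles (Saint-Jean-de-Monts, 1987), Exp. XVI.

\bibitem{MV} A. Mellet, A. Vasseur, A bound from below for the temperature in
compressible Navier--Stokes equations, Monatsh. Math. 157 (2009) 143--161.

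\bibitem{Kr} S.N. Kruzhkov, Nonlinear parabolic equations with two independent
variables, Tr. Mosk. Mat. Obs. 16 (1967) 329--346.

\bibitem{Hoff} D. Hoff, Global solutions of the Navier--Stokes equations for
multidimensional compressible flow with discontinuous initial data, J.
Differential Equations 120 (1995) 215--254.

\bibitem{Zl} A.A. Zlotnik, Uniform estimates and stabilization of symmetric
solutions of a system of quasilinear equations, Differ. Equ. 36 (2000) 701--716.

\bibitem{Tani} A. Tani, On the first initial-boundary value problem of
compressible viscous fluid motion, Publ. Res. Inst. Math. Sci. 13 (1977)
193--253.

\end{thebibliography}

\end{document}
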